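\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ch}{\widehat{\mathrm{ch}}_2}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Spec}{Spec}

\title[Arithmetic surfaces and Brill--Noether theory]{Poisson summation on arithmetic surfaces and a Brill--Noether theorem for number fields}
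\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a vanishing theorem for the Poisson summation formula attached to a finite subscheme of an arithmetic surface, together with an arithmetic form of Reider's theorem. Taking residues along horizontal curves, we deduce the analogue for number fields of the non-existence half of the Brill--Noether theorem. In each of infinitely many degrees there are infinitely many fields $K$ such that every point of $\PP^r(K)$ with $\Q$-linearly independent coordinates has height $\gg|d_K|^{r/(2r+2)}$. The $abc$ conjecture gives the same in every degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper uses residues and duality on arithmetic surfaces to study the number fields which lie on them. Having described the dualizing sheaf by residues, Morrow \cite[\S1.7]{Morrow} asked for a duality on an arithmetic surface which joins Grothendieck duality to Poisson summation. In geometry, duality becomes useful once it is accompanied by a vanishing theorem. We prove such a theorem for lattices of sections of adjoint bundles, and apply it to heights in number fields.

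Let $X$ be a regular arithmetic surface over $\Z$, with generic fibre $C$ and dualizing sheaf $\omega$. Let $\overline L$ be a hermitian line bundle of degree $d>0$ on $C$, and let $Z\subset X$ be a zero-dimensional closed subscheme, with $|Z|=\#\OO_Z$. In section \ref{section_poisson} we consider the Euclidean lattice
\[\Lambda_Z=H^0(X,\omega\otimes L\otimes I_Z).\]
By Poisson summation, small sections of $\omega\otimes L$ are equidistributed modulo $\Lambda_Z$ unless the dual lattice $\Lambda_Z^\vee$ has short vectors. Duality describes these vectors as extension classes, and residues along horizontal curves provide examples of them.

Section \ref{section_vanishing} bounds the dual vectors from below. For an arbitrary surface we show that a short dual vector forces the existence of a divisor of small height (theorem \ref{theorem_reider}). When $C$ has no divisors of small degree there is no exceptional case, and several vectors can be treated at once:

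\begin{theorem}\label{theorem_vanishing}
Suppose that the degree of every closed point of $C$ is divisible by $d$. Then for every $Z$ and all linearly independent $e_1,\dots,e_r\in\Lambda_Z^\vee$,
\[\log|Z|+\frac\pi2\sum_{i=1}^r\|e_i\|^2\ \ge\ \frac{r}{2r+2}\,\overline L^2.\]
\end{theorem}

In section \ref{section_brill_noether} we apply this to curves of genus one. For a number field $K$, let $d_K$ be its discriminant, and let
\[H_K(\alpha_0:\dots:\alpha_r)=N(\alpha_0\OO_K+\dots+\alpha_r\OO_K)^{-1}\prod_{\sigma:K\to\C}\max_i|\sigma\alpha_i|\]
be the height relative to $K$. Our main result is the following.

\begin{theorem}\label{main_theorem}
Let $d\ge2$, and assume one of the following:
\begin{enumerate}
\item $d=2n^2$ with $n$ odd;
\item the $abc$ conjecture holds.
\end{enumerate}
Then there are a constant $c>0$ and infinitely many number fields $K$ of degree $d$ such that, for every $r\ge1$ and all $\Q$-linearly independent $\alpha_0,\dots,\alpha_r\in K$,
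\[H_K(\alpha_0:\dots:\alpha_r)\ \ge\ c\,|d_K|^{r/(2r+2)}.\]
In particular, $H_K(1:\alpha)\ge c\,|d_K|^{1/4}$ for every $\alpha\in K\setminus\Q$.
\end{theorem}

We now explain where these statements and their proofs come from.

\subsection{The classical case of curves on a K3 surface}
The Brill--Noether theorem of Griffiths and Harris \cite{GH} says that a non-degenerate map from a general curve of genus $g$ to $\PP^r$ has degree at least $\frac{r}{r+1}g+r$. In the usual dictionary, $g$ corresponds to $\frac12\log|d_K|$ and the degree corresponds to $\log H_K$. Theorem \ref{main_theorem} is therefore the same inequality, up to a bounded term.

Lazarsfeld \cite{Lazarsfeld} proved the geometric theorem for a curve whose class generates the Picard group of a K3 surface, by attaching a vector bundle to each linear series. Our proof is modelled on his. The new observation is that an arithmetic surface whose generic fibre has genus one and index $d$ can replace the K3 surface. Genus one makes $\omega$ negligible, and the condition on the index plays the part of the condition on the Picard group.

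\subsection{Elements of small height in number fields}
If $\alpha$ generates a field $K$ of degree $d$, then $H_K(1:\alpha)\gg_d|d_K|^{1/(2d-2)}$, by Silverman \cite{Silverman}. Ruppert \cite{Ruppert} asked whether every field has a generator of about this height. Vaaler and Widmer \cite{VW} gave a negative answer for composite $d$, and Dubickas \cite{Dubickas} for odd $d$. For prime $d$, the published exponents known to me tend to zero like $1/d$. Ellenberg \cite{Ellenberg} asked how many points of low height $\PP^1(K)$ can have, with a view to torsion in class groups.

The exponents in theorem \ref{main_theorem} do not depend on $d$, and the bound applies to all irrational elements, whether or not they generate $K$. They are also the exponents which counting suggests. The main term in Schanuel's count \cite{Schanuel} of the points of $\PP^r(K)$ of height at most $B$ is $|d_K|^{-r/2+o(1)}B^{r+1}$, and this reaches $1$ at $B=|d_K|^{r/(2r+2)+o(1)}$.

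\subsection{Vanishing theorems on arithmetic surfaces}
Soul\'e \cite{Soule}, following Miyaoka, used the arithmetic Bogomolov inequality to bound from below the norms of classes in $H^1(X,L^{-1})$. That is the case $Z=\emptyset$, $r=1$ of the problem considered here, and we use his method of putting a metric on an extension. We rely on Moriwaki's inequality in arbitrary rank \cite{Moriwaki1}. The proof of theorem \ref{theorem_reider} follows Reider's proof for complex surfaces \cite{Reider}. The positivity of a destabilizing subsheaf in the arithmetic setting goes back to \cite{Moriwaki2}.

\subsection{What is not proved}
Theorem \ref{main_theorem} is unconditional only for the degrees in (i), and the fields obtained there have a quadratic subfield. In the other degrees the $abc$ conjecture is used once, to find square-free values of a polynomial. We do not prove an existence half of the Brill--Noether theorem, so the optimality of the exponents remains a heuristic. Finally, our Poisson formula concerns lattices of sections, and is not a duality on the ad\`eles of $X$.

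\subsection{Notation}
An \emph{arithmetic surface} is a regular, integral scheme $X$, flat and projective over $\Z$, whose generic fibre $C$ is a geometrically connected curve. The \emph{index} of $C$ is the greatest common divisor of the degrees of its closed points. Hermitian metrics are smooth and invariant under complex conjugation. A dot denotes the arithmetic intersection number.

For a form of type $(1,0)$ or $(0,1)$ on $C(\C)$ with values in a hermitian bundle, written locally as $v\,dz$ or $v\,d\bar z$, the square of its norm is $\int|v|^2\frac i2\,dz\wedge d\bar z$. This requires no metric on $C(\C)$.

\section{Poisson summation and residues}\label{section_poisson}

Fix $X$, $\overline L$ and $Z$ as in the introduction. The space $V=H^0(X,\omega\otimes L)\otimes\R$ is Euclidean for the norm just defined, and $\Lambda_Z$ is a lattice in it. We give $\Lambda_Z^\vee=\Hom(\Lambda_Z,\Z)$ the dual norm. Put $N=\dim V$. For $\eta_0\in V$ and $T>0$, Poisson summation reads
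\begin{equation}\label{poisson}
\sum_{\eta\in\eta_0+\Lambda_Z}\exp\Big(-\frac{\pi\|\eta\|^2}{T^2}\Big)
=\frac{T^N}{\covol\Lambda_Z}\sum_{e\in\Lambda_Z^\vee}\exp\big(-\pi T^2\|e\|^2+2\pi i\,e(\eta_0)\big).
\end{equation}
We give two descriptions of the vectors on the right.

\subsection{Dual vectors as extensions}

\begin{lemma}\label{lemma_duality}
There is a surjection $\Ext^1(L\otimes I_Z,\OO_X)\to\Lambda_Z^\vee$ which becomes Serre duality on $C$. If a class maps to $e$, then the harmonic $(0,1)$-form $\beta$ which represents it in $H^1(C(\C),L^{-1})$ has norm $\pi\|e\|$.
\end{lemma}

\begin{proof}
For a coherent sheaf $\mathcal F$, Grothendieck duality \cite{RD} gives
\[R\Hom(\mathcal F,\omega[1])\cong R\Hom_\Z(R\Gamma(X,\mathcal F),\Z).\]
Every bounded complex of abelian groups is quasi-isomorphic to the sum of its shifted cohomology groups. Hence $\Ext^1(\mathcal F,\omega)$ surjects onto $\Hom(H^0(X,\mathcal F),\Z)$. Take $\mathcal F=\omega\otimes L\otimes I_Z$, noting that $\omega$ is invertible.

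Over $\C$ the pairing is $e(\eta)=\pm\frac1{2\pi i}\int\beta\wedge\eta$. Cauchy--Schwarz gives $|\int\beta\wedge\eta|\le2\|\beta\|\|\eta\|$. When $\beta$ is harmonic, equality is attained by the holomorphic $\eta$ which is metrically dual to it. Thus $\|e\|=\|\beta\|/\pi$.
\end{proof}

\subsection{Dual vectors from residues}
Let $P$ be a closed point of $C$, with residue field $K$. Its closure is a curve $Y=\Spec R$, where $R$ is an order of $K$. Let
\[\mathfrak C=\{a\in K:\Tr_{K/\Q}(aR)\subseteq\Z\}\]
be the codifferent. The adjunction formula \cite[Chapter IV]{Lang} says that the residue at $P$ induces an isomorphism
\begin{equation}\label{adjunction}
\res_P:\omega(Y)|_Y\ \xrightarrow{\ \sim\ }\ \mathfrak C.
\end{equation}
In particular, $\mathfrak C$ is an invertible $R$-module.

\begin{lemma}\label{lemma_residue_vectors}
Take $L=\OO_X(Y)$, and let $1,f_1,\dots,f_r\in K$ be linearly independent over $\Q$. There is a zero-dimensional subscheme $Z\subset Y$ with
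\[|Z|\le[\OO_K:R]\,H_K(1:f_1:\dots:f_r)\]
such that the functionals $e_i(\eta)=\Tr_{K/\Q}(f_i\res_P\eta)$ are linearly independent elements of $\Lambda_Z^\vee$.
\end{lemma}

\begin{proof}
Put $M=R+\sum_iRf_i$ and $J=\{a\in R:aM\subseteq R\}$, and let $Z=\Spec R/J$. If $\eta\in\Lambda_Z$ then $\res_P\eta\in J\mathfrak C$ by (\ref{adjunction}). So $f_i\res_P\eta\in\mathfrak C$, and $e_i(\eta)\in\Z$.

Since $\mathfrak C$ is invertible, the dual of $M$ for the trace form is $J\mathfrak C$. Therefore
\[|Z|=[\mathfrak C:J\mathfrak C]=[M:R]\le[\OO_KM:\OO_K]\,[\OO_K:R].\]
The index $[\OO_KM:\OO_K]$ is the finite part of $H_K(1:f_1:\dots:f_r)$, and the archimedean part is at least $1$. This proves the bound.

By the residue theorem and Riemann--Roch, the image of $\res_P:H^0(C,\omega(P))\to K$ is the space of elements of trace zero. So if $\sum c_ie_i=0$ with $c_i\in\Q$, then $\sum c_if_i\in\Q$, and every $c_i$ is zero.
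\end{proof}

\section{Vanishing theorems}\label{section_vanishing}

\subsection{Hermitian extensions}
Let $E$ be a coherent sheaf on $X$ which is locally free on $C$ and carries a hermitian metric. As $X$ is regular, $\overline E$ has arithmetic Chern classes \cite{GS}. We write $\ch(\overline E)\in\R$ for the degree of its second Chern character. It equals $\frac12\overline E^2$ for a line bundle, and $\log\#H^0(X,E)$ for a sheaf of finite length. We use three known facts.

\smallskip
(A) \emph{The Bott--Chern formula} (\cite[\S10]{Deligne}, \cite{Soule}). Let $0\to S\to E\to Q\to0$ be an exact sequence of such sheaves, and give $S$ and $Q$ the metrics induced from $E$. Then $\det\overline E\cong\det\overline S\otimes\det\overline Q$, and
\[\ch(\overline E)=\ch(\overline S)+\ch(\overline Q)-\frac1{2\pi}\|\beta\|^2,\]
where $\beta$ is the second fundamental form, a $(0,1)$-form with values in $\mathcal Hom(Q,S)$.

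\smallskip
(B) \emph{The Bogomolov inequality} \cite{Moriwaki1}. If $E$ is locally free of rank $m$ on $X$, and semistable on the geometric generic fibre, then
\[\ch(\overline E)\le\frac1{2m}(\det\overline E)^2.\]
By uniqueness of the Harder--Narasimhan filtration, it is enough to check semistability over $\Q$.

\smallskip
(C) \emph{The Hodge index theorem} of Faltings and Hriljac (see \cite{Moriwaki3} for arbitrary metrics). If a hermitian line bundle $\overline M$ has degree zero on $C$, then $\overline M^2\le0$.

\begin{example}
The sign and constant in (A) can be checked on the sequence $0\to\OO(-1)\to\OO^2\to\OO(1)\to0$ on $\PP^1_\Z$. Here $\ch(\OO^2)=0$ and $\ch(\overline{\OO(\pm1)})=\frac14$, while
\[\|\beta\|^2=\int(1+|z|^2)^{-2}\,\tfrac i2\,dz\wedge d\bar z=\pi.\]
\end{example}

\begin{lemma}\label{lemma_extension}
Let $e_1,\dots,e_r\in\Lambda_Z^\vee$, and put $w=\log|Z|+\frac\pi2\sum_i\|e_i\|^2$. There is an extension
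\[0\to\OO_X^r\to E\to L\otimes I_Z\to0\]
whose class on $C$ is $(e_1,\dots,e_r)$, and a metric on $E$ inducing the given metrics on $\OO_X^r$ and $L$, with the following property. The sheaf $F=E^{\vee\vee}$ is locally free, $\det\overline F\cong\overline L$, and
\[\ch(\overline F)\ge\tfrac12\overline L^2-w.\]
If $E_C$ is semistable, then $w\ge\frac r{2r+2}\overline L^2$.
\end{lemma}

\begin{proof}
Lift each $e_i$ to an extension class by lemma \ref{lemma_duality}, and let $E$ be the resulting extension. On $C(\C)$ it has a smooth splitting for which the second fundamental form is the tuple $(\beta_1,\dots,\beta_r)$ of harmonic representatives. The splitting is unique, since $H^0(C(\C),L^{-1})=0$, and so it is compatible with complex conjugation. Declare it to be orthogonal.

We have $\ch(\overline L\otimes I_Z)=\frac12\overline L^2-\log|Z|$ and $\|\beta_i\|=\pi\|e_i\|$. So (A) gives $\det\overline E\cong\overline L$ and $\ch(\overline E)=\frac12\overline L^2-w$.

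The sheaf $E$ is torsion-free and $X$ is regular of dimension two. Hence $F$ is locally free and $F/E$ has finite length, which gives $\ch(\overline F)\ge\ch(\overline E)$. In the semistable case, (B) yields $\frac12\overline L^2-w\le\frac1{2r+2}\overline L^2$, as claimed.
\end{proof}

\subsection{The case of maximal index}

\begin{proof}[Proof of theorem \ref{theorem_vanishing}]
It is enough to show that the bundle $E_C$ of lemma \ref{lemma_extension} is semistable. Suppose not. Then it has a quotient bundle $Q$, stable over $\Q$, of slope less than $d/(r+1)$. So $\deg Q<d$. Every vector bundle on $C$ has degree divisible by $d$, and therefore $\deg Q\le0$.

There is no non-zero map $L\to Q$, since $\deg L>0$. Hence $\OO_C^r\to Q$ is non-zero, and $Q$ has a non-zero section. This section lies in a line subbundle of non-negative degree, so stability forces $Q\cong\OO_C$.

The map $\OO_C^r\to Q$ is thus given by a non-zero vector $(c_i)\in\Q^r$. As it extends to $E_C$, the push-out of the extension along it is split. This means that $\sum c_ie_i=0$, contrary to hypothesis.
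\end{proof}

\subsection{The general case}
With no hypothesis on $C$ the bundle may be unstable, and we obtain an analogue of Reider's theorem. This subsection is not needed for section \ref{section_brill_noether}.

\begin{theorem}\label{theorem_reider}
Let $0\ne e\in\Lambda_Z^\vee$, put $w=\log|Z|+\frac\pi2\|e\|^2$, and suppose that $\overline L^2>4w$. Then there are an effective divisor $D$ on $X$, and a metric on $\OO_X(D)$ for which the canonical section has norm at most $1$, such that
\begin{enumerate}
\item $0<\deg D_C<d/2$;
\item $\overline L\cdot\overline D-\overline D^2\le w$ and $\overline L\cdot\overline D<2w$;
\item $e\in\Lambda_{Z'}^\vee$ for some subscheme $Z'\subseteq Z\cap D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $F$ from lemma \ref{lemma_extension}, with $r=1$. The section $\OO_X\to F$ vanishes only at closed points. So $F/\OO_X=L\otimes I_{Z'}$ for some $Z'\subseteq Z$, and $e\in\Lambda_{Z'}^\vee$.

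By the same lemma, $F_C$ has a line subbundle of degree greater than $d/2$. Its saturation $M\subset F$ is reflexive, hence invertible. Give $M$ the induced metric. Since $\deg M_C>0$, the map $M\to L\otimes I_{Z'}$ is non-zero, and it has norm at most $1$. Let $D$ be its divisor, and put $\overline D=\overline L\otimes\overline M^{-1}$. Then $Z'\subseteq D$ and $\deg D_C<d/2$. If $\deg D_C$ were zero, the extension would split on $C$, whereas $e\neq0$. This proves (i) and (iii).

The sheaf $F/M$ has finite colength in $\OO_X(D)$. So (A) gives
\[\tfrac12\overline L^2-w\le\ch(\overline F)\le\tfrac12(\overline L-\overline D)^2+\tfrac12\overline D^2,\]
which is the first inequality of (ii).

Finally, put $\overline B=\overline L-2\overline D$, of degree $b>0$. We have just shown that $\overline B^2\ge\overline L^2-4w>0$. Applying (C) to $b\overline L-d\overline B$ gives
\[\overline L\cdot\overline B\ \ge\ \frac{b^2\overline L^2+d^2\overline B^2}{2bd}\ \ge\ \big(\overline L^2\,\overline B^2\big)^{1/2}\ >\ \overline L^2-4w.\]
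That is, $\overline L\cdot\overline D<2w$.
\end{proof}

For a sufficiently positive bundle, only the term $e=0$ of (\ref{poisson}) matters:

\begin{corollary}
Let $w_0\ge1$. Suppose that $\overline L$ has semipositive curvature, that $\overline L^2\ge4w_0$, and that $\overline L$ has degree at least $0$ on every vertical integral curve and at least $2w_0$ on every horizontal one. If $\log|Z|\le w_0-1$ and $T^2\ge2N$, then the sum over $\Lambda_Z^\vee$ in \textup{(\ref{poisson})} differs from $1$ by at most $2\exp(-T^2)$.
\end{corollary}

\begin{proof}
We may assume that $N\ge1$. A divisor $\overline D$ as in theorem \ref{theorem_reider} has a horizontal component, and $-\log\|1_D\|\ge0$. So $\overline L\cdot\overline D\ge2w_0$. The theorem therefore shows that $w\ge w_0$ for every $e\ne0$, whence $\|e\|\ge\rho:=\sqrt{2/\pi}$.

By packing, at most $(2j+3)^N\le\exp(T^2j^2)$ dual vectors satisfy $j\rho\le\|e\|<(j+1)\rho$, for each $j\ge1$. Each contributes at most $\exp(-2T^2j^2)$. Now sum over $j$.
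\end{proof}

\section{The Brill--Noether theorem for number fields}\label{section_brill_noether}

In this section $C$ is a curve of genus one and index $d\ge2$ over $\Q$, and $X$ is an arithmetic surface with generic fibre $C$. We first bound heights in the field of a single horizontal curve, and then construct curves to which the bound applies.

\subsection{Heights on a horizontal curve}
Fix a distance on $C(\C)$. We call a closed point of $C$ \emph{$\varepsilon$-separated} if its complex points are at distance at least $\varepsilon$ from one another.

\begin{proposition}\label{proposition_height}
For each $\varepsilon>0$ there is $c=c(X,\varepsilon)>0$ with the following property. Let $P$ be an $\varepsilon$-separated closed point of degree $d$, with residue field $K$ and closure $Y=\Spec R$. Then for all $\Q$-linearly independent $\alpha_0,\dots,\alpha_r\in K$,
\[[\OO_K:R]\ H_K(\alpha_0:\dots:\alpha_r)\ \ge\ c\,|\disc R|^{r/(2r+2)}.\]
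\end{proposition}

\begin{proof}
Note that $r<d$. All implied constants depend only on $X$ and $\varepsilon$.

\emph{Normalising the coordinates.} By Lagrange interpolation there is $c_1=c_1(d)>0$ such that, for each embedding $\sigma$, at most $r$ integers $j\in[0,rd]$ satisfy
\[\Big|\sum_{i=0}^rj^i\sigma\alpha_i\Big|<c_1\max_i|\sigma\alpha_i|.\]
Hence some $j\in[0,rd]$ satisfies this for no $\sigma$. Put $\alpha=\alpha_0+j\alpha_1+\dots+j^r\alpha_r$, and $f_i=\alpha_i/\alpha$ for $1\le i\le r$. Then $1,f_1,\dots,f_r$ are linearly independent and $|\sigma f_i|\le c_1^{-1}$. The change of coordinates is unimodular with bounded entries, so
\[H_K(1:f_1:\dots:f_r)\ll H_K(\alpha_0:\dots:\alpha_r).\]

\emph{The metric.} Let $\mu$ be the translation-invariant probability measure on $C(\C)$. Let $G$ be the exponentiated Arakelov--Green function, normalised by $\int\log G(z,\cdot)\,\mu=0$. Let $P_1,\dots,P_d$ be the complex points of $P$, and put a metric on $L=\OO_X(Y)$ by $\|1_Y\|=\prod_iG(P_i,\cdot)$. Its curvature is $d\cdot\mu$. The archimedean integral in the self-intersection therefore vanishes, and
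\[\overline L^2=\adeg(\overline L|_Y).\]

Fix any metric on $\omega$. The $\varepsilon$-separated $d$-tuples in $C(\C)$ form a compact set, over which the spaces $H^0(\omega(\sum P_i))$, their norms and their residue maps vary continuously. This has two consequences:
\begin{enumerate}
\item $|\res_{P_i}\eta|\ll\|\eta\|$ for all $\eta\in V$;
\item at each $P_i$, the isomorphism (\ref{adjunction}) changes norms by a factor bounded above and below.
\end{enumerate}

\emph{The self-intersection.} With the usual absolute values, $\mathfrak C$ has degree $\log[\mathfrak C:R]=\log|\disc R|$. So (ii) gives
\[\adeg(\overline\omega|_Y)+\adeg(\overline L|_Y)=\log|\disc R|+O(1).\]
Since $C$ has genus one, $\omega$ has a rational section with no zero or pole on $C$. Its divisor is a fixed vertical divisor, so it lies between $\operatorname{div}(1/a)$ and $\operatorname{div}(a)$ for some fixed positive integer $a$. Its norm is bounded above and below on $C(\C)$. As $Y$ has degree $d$, it follows that $\adeg(\overline\omega|_Y)=O(1)$. Thus
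\[\overline L^2=\log|\disc R|+O(1).\]

\emph{Conclusion.} Let $Z$ and $e_1,\dots,e_r$ be given by lemma \ref{lemma_residue_vectors}. By (i) and the bound on $|\sigma f_i|$, we have $\|e_i\|\ll1$. Theorem \ref{theorem_vanishing} now gives
\[\log|Z|\ge\frac r{2r+2}\log|\disc R|-O(1).\]
Combining this with the upper bound for $|Z|$ in lemma \ref{lemma_residue_vectors} completes the proof.
\end{proof}

\subsection{Fibres of a pencil}
Let $x:C\to\PP^1_\Q$ be a morphism of degree $d$ which is unramified over $0$ and $\infty$. Let $q\in\Z[x]$ be a separable polynomial whose roots are its branch points; $q$ is non-constant and $q(0)\ne0$. Take $X$ to be a projective desingularisation of the normalisation of $\PP^1_\Z$ in $\Q(C)$, so that $x$ extends to $X\to\PP^1_\Z$.

For $t\in\Z$, the fibre of $x$ over $t$ is an effective divisor of degree $d$. Since $C$ has index $d$, it is a single closed point $P_t$. Write $K_t$ for its residue field and $Y_t=\Spec R_t$ for its closure.

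\begin{lemma}\label{lemma_pencil}
There are a finite set $S$ of primes, containing the divisors of $q(0)$, and an integer $m\ge1$, with the following property. Let $\mathcal T$ be the set of positive multiples $t$ of $m$ such that $p^2\nmid q(t)$ for all $p\notin S$. Then, as $t\to\infty$ in $\mathcal T$,
\begin{enumerate}
\item $P_t$ is $\varepsilon$-separated, for some fixed $\varepsilon>0$;
\item $[\OO_{K_t}:R_t]$ is bounded;
\item $|d_{K_t}|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) holds because the complex points of $P_t$ converge to the $d$ distinct points over $\infty$.

Choose $S$ to contain the prime divisors of $q(0)$ and of the leading coefficient of $q$. Enlarge it so that the following hold over $\Z[S^{-1}]$: the surface $X$ is smooth; the morphism $x$ is finite and flat; and its non-\'etale locus is the closure of the ramification points on $C$. Away from $S$, the curve $Y_t$ is then defined by $x-t$.

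Let $t\in\mathcal T$, and let $\xi$ be a closed point of $Y_t$ over a prime $p\notin S$, with maximal ideal $\mathfrak m\subset\OO_{X,\xi}$. We claim that $Y_t$ is regular at $\xi$. This is clear if $x$ is \'etale at $\xi$. Otherwise $\xi$ lies on the closure of a ramification point. The function $q(x)$ vanishes to order at least two along that curve, so $q(x)\in\mathfrak m^2$. It follows that $p$ divides $q(t)$, and it does so exactly once. By smoothness $p\notin\mathfrak m^2$, so $q(x)-q(t)\notin\mathfrak m^2$. As $x-t$ divides $q(x)-q(t)$, we get $x-t\notin\mathfrak m^2$, proving the claim. Thus $R_t$ is maximal at every $p\notin S$.

For the primes of $S$, choose $u\in\Q(C)$ which is integral over $\Z[x]$ and takes distinct values at the $d$ geometric points over $0$. Let $\delta\in\Z[x]$ be the discriminant of its characteristic polynomial, so that $\delta(0)\ne0$. Choose $m$ such that, for all $p\in S$ and all multiples $t$ of $m$,
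\[\nu_p(\delta(t))=\nu_p(\delta(0))\quad\text{and}\quad\nu_p(q(t))=\nu_p(q(0)).\]
Since $X$ is normal, $u$ is regular on $x^{-1}(\mathbb A^1_\Z)$, which contains $Y_t$. So $R_t$ contains the order $\Z[u(P_t)]$, whose discriminant is $\delta(t)$. This bounds the $p$-part of $[\OO_{K_t}:R_t]$ for $p\in S$, and proves (ii).

Finally, suppose that $p\notin S$ divides $q(t)$. The section $t$ then meets the closure of a branch point above $p$, so $Y_t$ meets the non-\'etale locus of $x$ above $p$. As $R_t$ is maximal at $p$, this prime ramifies in $K_t$. Hence the prime-to-$S$ part of $q(t)$, which is square-free, divides $d_{K_t}$. The $S$-part of $q(t)$ is constant, and (iii) follows.
\end{proof}

\subsection{The main result}

\begin{proof}[Proof of theorem \ref{main_theorem}]
We have $|\disc R_t|\ge|d_{K_t}|$. So by proposition \ref{proposition_height} and lemma \ref{lemma_pencil}, it is enough to find a curve $C$ of genus one and index $d$, and a morphism $x$ as above, for which $\mathcal T$ is infinite.

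(i) Let $C_0$ be the smooth projective curve
\[y^2=-(x^2+1)(x^2+2),\]
and let $A$ be its Jacobian. The curve $C_0$ has no real point, and it has a morphism of degree two to $\PP^1$. So it has index two, and its class $\gamma_0\in H^1(\Q,A)$ has order two.

Clark and Sharif \cite{CS} proved that every elliptic curve over a number field has torsors of period $n$ and index $n^2$, for every $n>1$. Let $\gamma_1\in H^1(\Q,A)$ be the class of such a torsor, or zero if $n=1$. Let $C$ be the torsor of class $\gamma_0+\gamma_1$.

As $n$ is odd, both $\gamma_0$ and $\gamma_1$ are multiples of the class of $C$. A number field over which $C$ has a point therefore splits both, and its degree is divisible by $2n^2$. On the other hand, $\operatorname{Pic}^nC$ is the torsor of class $n(\gamma_0+\gamma_1)=\gamma_0$. So $P\mapsto[nP]$ defines an \'etale morphism $C\to C_0$ of degree $n^2$. Composing with the coordinate $x$ gives a morphism $C\to\PP^1$ of degree $2n^2=d$. In particular, $C$ has index exactly $d$.

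This morphism is unramified over $0$ and $\infty$, and we may take $q=(x^2+1)(x^2+2)$. The polynomial $q(mx)$ is a product of two quadratics whose values are coprime. It has no fixed square divisor, since $q(0)=2$. It therefore takes square-free values at a positive proportion of positive integers \cite{Ricci}. (The elementary sieve suffices, since $p^2\mid q(t)$ forces $p\le t+1$.) Thus $\mathcal T$ is infinite.

(ii) Clark \cite{Clark} proved that there are curves of genus one over $\Q$ of every index. Let $C$ have index $d$. By Riemann--Roch it has a non-constant function $x$ of degree at most $d$, and the degree must equal $d$. After a fractional linear substitution, $x$ is unramified over $0$ and $\infty$.

Granville \cite[Theorem 1]{Granville} deduced the following from the $abc$ conjecture. If $f\in\Z[x]$ is separable, then there is a divisor $B$ of the greatest common divisor of its values such that $f(j)/B$ is square-free for a positive proportion of positive integers $j$. Take $f=q(mx)$. Then $B$ divides $q(0)$, so its prime factors lie in $S$. Again $\mathcal T$ is infinite.
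\end{proof}

\end{document}
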